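\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\loc}{\mathcal{I}^{\mathtt{loc}}}
\newcommand{\glo}{\mathcal{I}^{\mathtt{glo}}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ee}{\mathbf{e}}

\title{Tight Bounds for the Locally and Globally Optimizing\\ Strategy Iteration Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the worst-case growth rate of the two standard deterministic variants of strategy improvement for parity games. On games of polynomial size in which the improving player owns $n$ nodes, the locally and the globally optimizing policy both take $2^{n\pm o(n)}$ iterations in the worst case. One family gives the lower bound for both policies, and the upper bound holds whatever the outdegrees are. On simple stochastic games, and already on Markov decision processes, the locally optimizing policy can be much slower. With $n$ states and $m$ actions it may take $\lfloor m/7n\rfloor^{n-2}$ iterations, which is close to the number of all strategies.
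\end{abstract}

\section{Introduction}

We study the exact worst case of strategy improvement. The method goes back to Howard \cite{How60} for Markov decision processes (MDPs). It was adapted to payoff games by Puri \cite{Pur95} and to parity games by V\"oge and Jurdzi\'nski \cite{VJ00}. It repeatedly evaluates a strategy of player~0 and changes it according to an \emph{improvement policy}. The \emph{locally optimizing policy}, also known as switch-all or Howard's rule, moves every node to its currently best successor. Schewe's \emph{globally optimizing policy} \cite{Sch08} selects the best strategy that can be reached in one improvement step. Throughout, $n$ is the number of nodes of player~0, which is the dimension of the space being searched, and $N$ is the number of all nodes.

Friedmann \cite{Fri11} proved that both policies need exponentially many iterations on parity games, and transferred this to mean payoff, discounted payoff and simple stochastic games. His two families spend five and twelve nodes of player~0 on each bit of a counter, so they give about $2^{n/5}$ and $2^{n/12}$ iterations. Fearnley \cite{Fea10} and Hollanders, Delvenne and Jungers \cite{HDJ12} adapted the construction to MDPs and obtained $\Omega(2^{n/7})$. Recently, Zhong and Ye \cite{ZY26} proved a bound of $2^{\Omega(n)}$ even for deterministic MDPs with two actions per state. In abstract models with two choices per node, the known bounds are $\Omega(2^{n/2})$ for acyclic unique sink orientations \cite{SS05} and $\Omega(1.4269^n)$ for order-regular matrices \cite{GHDJ14}. Ashutosh et al.\ \cite{ACD20} obtained $\Omega(k^{n/2})$ on MDPs with $k$ actions per state for a purpose-built single-switch rule, and left the dependence on $k$ open for rules that select the best action.

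The upper bounds are far away. For outdegree $k$, Mansour and Singh \cite{MS99} bound the locally optimizing policy by $O(k^n/n)$. For outdegree two, Luttenberger \cite{Lut08} bounds a variant of strategy iteration on parity games by $O(1.724^n)$. Counting valuations gives $2^N N^{O(1)}$ for parity games. For games of polynomial size, the worst case of both policies was therefore only known to lie between $2^{\Omega(n)}$ and $2^{O(n\log n)}$.

We close this gap for parity games. We show that both policies always stop within $2^n(N+1)^{9+4\log_2 n}$ iterations (Theorem~\ref{thm:upper}). We also give games with $O(n^2)$ nodes on which both need $2^{n-o(n)}$ iterations (Theorem~\ref{thm:lower}). So the base of the exponential is exactly~$2$. For every $\varepsilon>0$, the base $2-\varepsilon$ is already reached with a linear number of nodes and a quadratic number of edges. The lower bound carries over to the other three classes of games.

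The upper bound also shows that the standard reductions from parity games cannot produce more than $2^{n+o(n)}$ iterations on $1$-sink games of polynomial size. We therefore treat simple stochastic games directly, and find that they are much worse (Theorem~\ref{thm:ssg}). On MDPs with $n$ states and $m$ actions, the locally optimizing policy may need $\lfloor m/7n\rfloor^{n-2}$ iterations, while there are at most $(m/n)^n$ strategies. With at most $k$ actions per state it may need $(\Omega(k/\log k))^{n-3}$ iterations, so the exponent in the bound of Mansour and Singh is asymptotically optimal as $n$ and $k$ grow. To our knowledge, no superexponential lower bound was known for this policy.

Several ingredients come from earlier work. From \cite{Fri11} we take sink games, cycles that force player~1 to use an exit, selector nodes, the idea of keeping cycles open by a supply of small improvements, and the need to announce a reset early when the policy looks ahead. Classifying iterations by their set of improvable nodes is due to Mansour and Singh \cite{MS99}. Using self-loops to control which action looks best appears in \cite{FS14,CY22}.

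Sections~\ref{sec:games} and~\ref{sec:policies} recall the algorithm and the two policies. Section~\ref{sec:upper} proves the upper bound and Section~\ref{sec:lower} the matching lower bound. Section~\ref{sec:other} deals with payoff games and stochastic games.

\section{Parity Games and Strategy Improvement}\label{sec:games}

We follow the notation of \cite{Fri11}. A \emph{parity game} $G=(V,V_0,V_1,E,\Omega)$ is a finite directed graph without dead ends, with a partition $V=V_0\cup V_1$ and an injective priority function $\Omega:V\to\mathbb N$. We put $N=|V|$ and $n=|V_0|\ge1$. Player~0 wins a play if the highest priority seen infinitely often is even. All strategies are positional.

Given strategies $\sigma$ and $\tau$ of the two players, the play from $v$ ends in a cycle. The node $w$ of highest priority on this cycle is the \emph{cycle component} of $v$. The \emph{valuation} of $v$ consists of $w$, the set of nodes of priority above $\Omega(w)$ that are visited before $w$, and the length of the path to $w$. Valuations are compared first by $(-1)^{\Omega(w)}\Omega(w)$. The rest of the comparison is conveniently expressed by vectors.

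Order the finitely supported integer sequences, indexed by $\mathbb N$, by the sign of the last nonzero entry of their difference. The \emph{level} of a nonzero vector is the index of its last nonzero entry, and $\ee_p$ is the $p$-th unit vector. Relative to $w$, a node $u\ne w$ has \emph{weight}
\[
\omega(u)=\begin{cases}(-1)^{\Omega(u)}\,\ee_{\Omega(u)}&\text{if }\Omega(u)>\Omega(w),\\ -(-1)^{\Omega(w)}\,\ee_0&\text{otherwise.}\end{cases}
\]
Two valuations with cycle component $w$ then compare exactly as the total weights of their paths to $w$, where $w$ itself is not counted.

Every strategy $\sigma$ of player~0 has a counterstrategy $\tau_\sigma$ that minimizes all valuations at once. We write $\Xi_\sigma(v)$ for the resulting valuation, $u\prec_\sigma u'$ for $\Xi_\sigma(u)\prec\Xi_\sigma(u')$, and $\unlhd$ for the pointwise order. The \emph{arena} of $\sigma$ consists of all edges of player~1 and all edges $(v,u)$ of player~0 with $\sigma(v)\preceq_\sigma u$. The strategy is \emph{improvable} if $\sigma(v)\prec_\sigma u$ for some such edge.

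\begin{fact}[\cite{VJ00}]\label{fact:vj}
Let $\sigma$ be a strategy of player~0.
\begin{enumerate}
\item If $v\in V_1$ is not its own cycle component, then $\tau_\sigma(v)$ is a $\prec_\sigma$-minimal successor of $v$.
\item If $\sigma'$ lies in the arena of $\sigma$, then $\Xi_\sigma\unlhd\Xi_{\sigma'}$.
\item If $\sigma$ is not improvable, then $\Xi_{\sigma'}\unlhd\Xi_\sigma$ for all $\sigma'$.
\end{enumerate}
\end{fact}

\section{Improvement Policies}\label{sec:policies}

An \emph{improvement policy} maps an improvable strategy $\sigma$ to a strategy in its arena that chooses a strictly better successor at some node. The algorithm applies the policy as long as the strategy is improvable. The \emph{locally optimizing policy} $\loc$ chooses a $\prec_\sigma$-maximal successor at every node. The \emph{globally optimizing policy} $\glo$ chooses a strategy whose valuation is $\unlhd$-greatest among all strategies in the arena.

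\begin{lemma}\label{lem:glo}
Let $\sigma'=\glo(\sigma)$.
\begin{enumerate}
\item If $v\in V_0$ is not its own cycle component under $\sigma'$, then $u\preceq_{\sigma'}\sigma'(v)$ for every edge $(v,u)$ in the arena of $\sigma$.
\item Let $\varrho$ be a strategy in this arena under which no $v\in V_0$ is its own cycle component. If $u\prec_\varrho\varrho(v)$ for all arena edges $(v,u)$ with $v\in V_0$ and $u\neq\varrho(v)$, then $\sigma'=\varrho$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is not its own cycle component, its valuation determines that of its chosen successor. Hence two strategies with the same valuations choose equally valued successors at $v$.

If (1) failed, redirecting $v$ to $u$ would give a strategy in the arena that is at least as good as $\sigma'$, by Fact~\ref{fact:vj}(2). It would then have the same valuations as $\sigma'$, a contradiction. In (2), Fact~\ref{fact:vj}(3) applied to the arena gives $\Xi_\varrho=\Xi_{\sigma'}$, and so $\sigma'(v)=\varrho(v)$ for all $v\in V_0$.
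\end{proof}

\section{Upper Bound for Both Policies}\label{sec:upper}

We show that the same set of improvable nodes can occur only quasi-polynomially often. The proof recurses into parts of the game, so we first isolate the properties of the iteration that such parts inherit.

\subsection{Runs}

A \emph{run} consists of the following data.
\begin{itemize}
\item A set $K\subseteq V$ and a \emph{target} $z\in V\setminus K$. Only edges from $K$ to $K\cup\{z\}$ are considered.
\item Weights $\omega(v)=\pm\ee_p$ for $v\in K$. No two nodes have the same positive level, and all weights of level $0$ have the same sign. In particular, a nonempty set of nodes has nonzero total weight.
\item An interval $I$ of times and, for each $t\in I$, a choice $\nu_t(v)$ of a successor for every $v\in K$, such that following $\nu_t$ always leads to $z$.
\end{itemize}
Put $y_t(z)=0$ and $y_t(v)=\omega(v)+y_t(\nu_t(v))$. The \emph{gain} of an edge $(v,u)$ at time $t$ is $y_t(u)-y_t(\nu_t(v))$. We require two properties.
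\begin{enumerate}
\item[(R1)] All edges of player~1 have nonnegative gain at all times.
\item[(R2)] Let $t,t+1\in I$ and $v\in K\cap V_0$. The edge $(v,\nu_{t+1}(v))$ has nonnegative gain at time $t$. Moreover, either it has the largest gain among the edges of $v$ at time $t$, or no edge of $v$ with nonnegative gain at time $t$ has positive gain at time $t+1$.
\end{enumerate}
Let $S_t$ be the set of nodes of player~0 that have an edge of positive gain at time $t$.

Suppose that $K'\subseteq K$ and $z'\in(K\cup\{z\})\setminus K'$ satisfy $\nu_t(K')\subseteq K'\cup\{z'\}$ throughout a subinterval of $I$. The restriction to $K'$, $z'$ and this subinterval is again a run, because the remaining edges keep their gains.

\begin{lemma}\label{lem:progress}
Let $t,t+1\in I$. Then $y_{t+1}\ge y_t$ pointwise, and $y_{t+1}(v)-y_t(v)$ is at least the gain at time $t$ of every edge $(v,u)$ of player~0.
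\end{lemma}

\begin{proof}
The difference $y_{t+1}(v)-y_t(v)$ is the sum of the gains at time $t$ along the $\nu_{t+1}$-path from $v$, and all of these are nonnegative. This proves the first claim, and also the second under the first alternative of (R2). Under the other alternative, an edge $(v,u)$ of nonnegative gain satisfies $y_{t+1}(v)\ge\omega(v)+y_{t+1}(u)\ge\omega(v)+y_t(u)$.
\end{proof}

Let $p\ge-1$. The \emph{$p$-truncation} of a vector sets the entries of index at most $p$ to zero. It is additive and weakly monotone. A node of $K$ is \emph{$p$-large} if its weight has level above $p$. The \emph{$p$-head} of $v$ at time $t$ is the first node after $v$ on its $\nu_t$-path that is $p$-large or equal to $z$.

\begin{lemma}\label{lem:rigid}
Let $t<t'$ be times in $I$. Suppose that all positive gains of player~0 at time $t$ have level at most $p$, and that every node of $S_t$ has the same $p$-head at times $t$ and $t'$. Then $y_t$ and $y_{t'}$ have the same $p$-truncation. In particular, $S_t=\emptyset$ implies $y_t=y_{t'}$.
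\end{lemma}

\begin{proof}
Denote $p$-truncation by a bar, and let $\delta=\bar y_{t'}-\bar y_t\ge0$. Suppose that $\max\delta>0$, and let $C\subseteq K$ be the set on which the maximum is attained. Call an edge $(v,u)$ \emph{tight} if $\bar y_t(v)=\bar\omega(v)+\bar y_t(u)$. The edges of $\nu_t$ are tight. A simple cycle of tight edges has truncated weight zero, so it contains no $p$-large node.

Put $\mu(v)=\nu_{t'}(v)$ for $v\in V_0$ and $\mu(v)=\nu_t(v)$ for $v\in V_1$. By (R1) at time $t'$ and by the assumption on the gains at time $t$,
\begin{equation}\label{eq:mu}
y_{t'}(v)\le\omega(v)+y_{t'}(\mu(v)),\qquad \bar y_t(v)\ge\bar\omega(v)+\bar y_t(\mu(v)).
\end{equation}
Hence $\delta(v)\le\delta(\mu(v))$. For $v\in C$ it follows that $\mu(v)\in C$ and that $(v,\mu(v))$ is tight.

Start anywhere in $C$ and follow $\mu$ until a cycle closes. By the first inequality in \eqref{eq:mu} its weight is nonnegative, and hence positive. This weight is the sum of the gains of its edges at time $t$. Its edges of player~1 have gain zero, so it contains a node $v\in S_t$. Let $a$ be the common $p$-head of $v$ at the two times. Then $\delta(a)=\delta(v)$, so $a$ is a $p$-large node of $C$. It is reached from $v$ along edges of $\nu_t$.

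Thus from every node of $C$, a nonempty walk of tight edges leads to a $p$-large node of $C$. Repeating this gives a tight cycle through a $p$-large node, a contradiction. The last claim is the case $p=-1$.
\end{proof}

\subsection{Upper Bound Proof}

\begin{lemma}\label{lem:count}
In any run, a nonempty set $S$ equals $S_t$ for at most $F(|S|)$ times $t$, where $F(s)=(N+1)^{4+4\log_2 s}$.
\end{lemma}

\begin{proof}
We use induction on $|S|$. For a time $t$ with $S_t=S$, let $p\ge0$ be least such that all positive gains of player~0 have level at most $p$ and all nodes of $S$ have the same $p$-head. This $p$ is zero or the level of a node. Group the times by $p$ and by the common head. There are at most $(N+1)^2$ groups.

Fix a group, and let $J$ be the smallest interval containing it. By Lemmas~\ref{lem:progress} and~\ref{lem:rigid}, the $p$-truncation of $y_t$ is constant on $J$. So entry $p$ of each $y_t(v)$ is nondecreasing on $J$.

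If $p=0$, each of these entries increases at most $N$ times. By Lemma~\ref{lem:progress}, every time of the group except the last is followed by an increase. The group thus has at most $N^2+1$ elements.

If $p>0$, each entry increases at most once. Then $J$ splits into at most $N+1$ intervals on which the $(p-1)$-truncation $\bar y$ is constant. Let $J'$ be one of them. From now on, ``large'' and ``head'' refer to $p-1$. The vector $\bar y(v)$ records the set of large nodes on the path from $v$, so $\bar y$ is injective on the large nodes together with $z$. The head of $v$ is the unique such node $a$ with $\bar y(a)=\bar y(v)-\bar\omega(v)$. Heads are therefore constant on $J'$.

Consider the times of the group in $J'$, other than the last time of $J'$. At these times no positive gain of player~0 has level $p$, by Lemma~\ref{lem:progress}. If there is such a time, the minimality of $p$ shows that $S$ has at least two heads. Choose a head $z'$ such that the set $K'$ of all nodes with head $z'$ satisfies $1\le|S\cap K'|\le|S|/2$, and restrict the run to $K'$, $z'$ and $J'$. At the times considered, an edge $(v,u)$ of positive gain with $v\in K'\cap V_0$ has $\bar y(u)=\bar y(z')$. So $u\in K'\cup\{z'\}$, and the edge survives the restriction. The set of improvable nodes of the restricted run is thus $S\cap K'$. By induction there are at most $F(|S|/2)$ such times.

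For $|S|=1$, each group has at most $N^2+1$ elements, and the claim follows. For $|S|\ge2$, each group has at most $2(N+1)F(|S|/2)$ elements, and $2(N+1)^3F(|S|/2)\le F(|S|)$.
\end{proof}

\begin{theorem}\label{thm:upper}
On every parity game and from every initial strategy, strategy improvement with $\loc$ or with $\glo$ takes at most $2^n(N+1)^{9+4\log_2 n}$ iterations.
\end{theorem}

\begin{proof}
Valuations never decrease, so the iteration splits into at most $N^2$ intervals on which all cycle components are constant. Fix such an interval and a cycle component $w$. Let $K$ consist of the other nodes with cycle component $w$, and let $\nu_t$ combine the $t$-th strategy with its counterstrategy. This is a run with target $w$. Indeed, (R1) is Fact~\ref{fact:vj}(1), and (R2) holds by the definition of $\loc$ or by Lemma~\ref{lem:glo}(1).

An iteration within the interval that changes a valuation has $S_t\ne\emptyset$ in one of these at most $N$ runs, by Lemma~\ref{lem:rigid}. By Lemma~\ref{lem:count}, fewer than $(N+1)^3\,2^nF(n)$ iterations change a valuation in total. While the valuations stay the same, each iteration moves some node to a better successor and none to a worse one. This can happen at most $N^2$ times in a row. Multiplying by $N^2+1$ gives the bound.
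\end{proof}

\section{Lower Bound for Both Policies}\label{sec:lower}

Our games implement a counter with $L$ digits. Each digit uses only $b+2$ nodes of player~0 and yet takes $2^{b-O(\log b)}$ values. Value $r$ is represented by a set $U_r$ of nodes that have closed a system of cycles. The other nodes of the digit follow a \emph{signal}, which is replaced by a better one in every iteration. Their order of valuation is reversed each time. Because of this reversal, moving towards a higher system of cycles is unattractive even under lookahead.

We first choose the sets $U_r$. Then we give the construction, describe the four phases of one increment, and verify that both policies pass through them.

\subsection{Digit Codes}

We need an ordered relative of a cover-free family \cite{KS64}.

\begin{lemma}\label{lem:code}
For every sufficiently large $b$ there are sets $U_1,\dots,U_M\subseteq\{1,\dots,b\}$ with $2^{b-O(\log b)}\le M\le2^b$ such that, with $U_{-1}=U_0=\emptyset$,
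\begin{equation}\label{eq:code}
|U_r\setminus(U_{s-1}\cup U_s)|\ge2\qquad\text{for all }0\le s<r\le M.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\ell=O(\log b)$ with $\ell\ge2$ and $b^4\ell(2/3)^{\ell-1}<1$. Split $\{1,\dots,b\}$ into $\ell$ triples and $b_0=b-3\ell$ further elements. List the $\lfloor b_0/2\rfloor$-subsets of the latter as $Y_1,\dots,Y_M$, so that consecutive sets differ by exchanging one element. This is the revolving door order \cite{NW78}, and $M\ge2^{b_0}/(b_0+1)$.

We choose $U_r=Y_r\cup\Lambda_r$ for $r=1,2,\dots$ in turn, where $\Lambda_r$ has one element from each triple. Then \eqref{eq:code} holds for $s=0$, and it holds whenever $|Y_r\setminus Y_s|\ge3$. At most $b^4$ indices $s<r$ remain. For each of them, a uniformly random $\Lambda_r$ has fewer than two elements outside $U_{s-1}\cup U_s$ with probability at most $\ell(2/3)^{\ell-1}$. So a suitable $\Lambda_r$ exists.
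\end{proof}

Put $\hat U_r=U_r\cup\{0\}$ for $0\le r\le M$. For $0\le r<M$, put $R_r=U_{r+1}\setminus U_r$ and fix $w_r\in U_{r+1}\setminus(U_{r-1}\cup U_r)$. Note that $|R_r|\ge2$.

\subsection{Lower Bound Construction}

The game $G_{L,b}$ is given in Table~\ref{tab:game}. Unless stated otherwise, the indices range over $1\le j\le L$, $0\le r\le M$ and $0\le a\le b$. We write $g_{j,0}$ as a second name for $h_{j,0}$. The \emph{signals} are the nodes $f_{j,r}$ (type~0), $\alpha$ (type~1), $\beta_{j,r}$ (type~2) and $\gamma_{j,r}$ (type~3). We call $d_{j,a}$ a \emph{storage node} and $d_{j,0}$ the \emph{anchor} of digit $j$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c|l}
Node & Player & Priority & Successors\\\hline
$x$ & 1 & $1$ & $x$\\\hline
$k_j$ \ ($0\le j\le L$) & 0 & negligible & $x$; \ $f_{j',r}$ ($j'>j$, $r\ge1$)\\
$d_{j,0}$ & 0 & negligible & $e_{j,0,r}$ (all $r$)\\
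$d_{j,a}$ \ ($a\ge1$) & 0 & negligible & $e_{j,a,r}$ ($a\in U_r$); \ $q_{j,r}$ ($a\in R_r$); \ $o_{\theta,a}$ (all $\theta$)\\
$e_{j,a,r}$ \ ($a\in\hat U_r$) & 1 & negligible & $h_{j,r}$; \ $l_{j,a'}$ ($a'\in\hat U_r\setminus\{a\}$)\\
$q_{j,r}$ \ ($r<M$) & 1 & negligible & $\lambda$; \ $g_{j,r}$; \ $g_{j',M}$ ($j'<j$)\\\hline
$l_{j,a}$ & 1 & even & $d_{j,a}$\\
$o_{\theta,a}$ \ ($\theta$ a signal, $a\ge1$) & 1 & even & $\theta$\\
$\alpha$ & 1 & even & $k_0$\\
$\beta_{j,r}$ \ ($r<M$) & 1 & odd & $q_{j,r}$; \ $d_{j,w_r}$\\
$\lambda$ & 1 & even & $k_0$\\
$\gamma_{j,r}$ \ ($r<M$) & 1 & odd & $g_{j,r}$; \ $d_{j,w_r}$\\\hline
$g_{j,r}$ \ ($r\ge1$) & 1 & odd & $h_{j,r}$; \ $d_{j,0}$\\
$f_{j,r}$ \ ($r\ge1$) & 1 & odd & $h_{j,r}$; \ $d_{j,0}$\\
$h_{j,r}$ & 1 & even & $k_j$
\end{tabular}
\caption{The Lower Bound Game $G_{L,b}$}\label{tab:game}
\end{table}

The priorities are distinct, have the listed parities, and increase in the order
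\[
x<\text{negligible nodes}<l_*<o_*<\alpha<\beta_*<\lambda<\gamma_*<\text{block }1<\dots<\text{block }L,
\]
where block $j$ is
\[
h_{j,0}<g_{j,1}<f_{j,1}<h_{j,1}<\dots<g_{j,M}<f_{j,M}<h_{j,M}.
\]
For a signal $\theta$ of type 0 or 2, the priority of $o_{\theta,a}$ increases with $a$. For type 1 or 3, it decreases with $a$. All other choices are arbitrary.

The nodes have the following roles. The selector $k_j$ points to the next nonzero digit above $j$. The node $g_{j,r}$ is profitable exactly when digit $j$ has value $r$. The node $q_{j,r}$ is profitable when, in addition, all lower digits are maximal. It then draws the nodes of $R_r$ away from the signals, which lets the next system of cycles close.

\begin{fact}\label{fact:size}
$G_{L,b}$ has $L(b+2)+1$ nodes of player~0, $O(LbM)$ nodes and $O(L^2b^2M)$ edges.
\end{fact}

Weights are taken relative to $x$. Let $\bar\omega$ be the weight with the negligible nodes counted as zero, and write $[v]=\ee_{\Omega(v)}$.

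\begin{lemma}\label{lem:eval}
Let $\sigma$ be a strategy, and let $\val$ satisfy $\val(x)=0$ and, for $v\ne x$,
\[
\val(v)=\bar\omega(v)+\val(\sigma(v))\quad(v\in V_0),\qquad
\val(v)=\bar\omega(v)+\min_{(v,u)\in E}\val(u)\quad(v\in V_1).
\]
Then every node has cycle component $x$, and $\val(u)<\val(u')$ implies $u\prec_\sigma u'$.
\end{lemma}

\begin{proof}
Every cycle other than the loop at $x$ contains a node that is not negligible, so its $\bar\omega$-weight is nonzero. If the cycle conforms to $\sigma$, the equations make this weight nonnegative, so its highest priority is even. Following $\sigma$ and minimizing edges cannot close such a cycle, since its weight would be zero. Hence player~1 can reach $x$, and this is his best cycle component. Finally, $\val(v)$ is the least $\bar\omega$-weight of a path to $x$ that conforms to $\sigma$. So it is a truncation of the vector representing $\Xi_\sigma(v)$.
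\end{proof}

We call $\val(v)$ the \emph{value} of $v$. Apart from the loop at $x$, the nodes of player~1 induce an acyclic graph. The values of the nodes of player~0 thus determine all the others.

\subsection{Phases}

Let $c\in\{0,\dots,M\}^L$ be a counter state other than $(M,\dots,M)$. Let $i$ be the least index with $c_i<M$, and put
\[
s=c_i,\qquad R=R_s,\qquad Q=\hat U_s\cap\hat U_{s+1}.
\]
The next state $c^+$ has $c_i^+=s+1$, has $c_j^+=0$ for $j<i$, and agrees with $c$ elsewhere. If $c\neq0$, let $j_0$ be the least index with $c_{j_0}>0$. The signals used during this increment are
\[
\theta_0=f_{j_0,c_{j_0}},\quad\theta_1=\alpha,\quad\theta_2=\beta_{i,s},\quad\theta_3=\gamma_{i,s},\quad\theta_4=f_{i,s+1}.
\]
Note that $\theta_4$ is the signal $\theta_0$ of $c^+$. In phase $p$, we say that $d_{j,a}$ \emph{rides} if it moves to $o_{\theta_p,a}$.

In a \emph{$c$-phase $p$ strategy}, $k_j$ moves to $f_{j',c_{j'}}$ for the least $j'>j$ with $c_{j'}>0$, and to $x$ if there is none. The node $d_{j,a}$ moves to $e_{j,a,c_j}$ if $a\in\hat U_{c_j}$, and rides otherwise. The following exceptions apply.
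\begin{description}
\item[Phase 0] (only for $c\ne0$). For $j<j_0$, the anchor $d_{j,0}$ moves to $e_{j,0,M}$.
\item[Phase 1.] For $a\in R$, the node $d_{i,a}$ moves to $q_{i,s}$. At most one of these nodes may move to $e_{i,a,s+1}$ instead.
\item[Phase 2.] For $a\in R$, the node $d_{i,a}$ moves to $e_{i,a,s+1}$.
\item[Phase 3.] For $a\in\hat U_{s+1}$, the node $d_{i,a}$ moves to $e_{i,a,s+1}$. All $d_{j,a}$ with $j<i$ and $a\ge1$ ride.
\end{description}

To describe the values, put
\[
X_j=\sum_{j'>j,\ c_{j'}>0}\bigl([h_{j',c_{j'}}]-[f_{j',c_{j'}}]\bigr),\qquad X=X_0,\qquad H_{j,r}=[h_{j,r}]+X_j.
\]
Let $T_j=H_{j,c_j}-[g_{j,c_j}]$ if $c_j>0$, and $T_j=H_{j,0}$ otherwise. Finally, put
\begin{gather*}
Z_0=X,\qquad Z_1=X+[\alpha],\qquad Z_2=X+[\lambda]-[\beta_{i,s}],\\
Z_3=T_i-[\gamma_{i,s}],\qquad Z_4=H_{i,s+1}-[f_{i,s+1}].
\end{gather*}
Then $Z_4$ is the vector $X$ of $c^+$.

Write $A\ll A'$ if $A'-A$ is positive and has level at least $\Omega(\alpha)$. Write $A\approx A'$ if $A'-A$ is zero or has level below $\Omega(\alpha)$. The vectors $T_j-X$ and $H_{j,c_j}-X$ are positive with level in block $j$, and $Z_3-X$ and $Z_4-X$ are positive with level in block $i$. Comparing leading terms gives
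\begin{gather}
Z_0\ll Z_1\ll Z_2\ll X+[\lambda]\ll Z_3\ll H_{i,s}\ll Z_4\ll H_{i,s+1},\label{eq:chain}\\
X+[\lambda]\ll T_j\le H_{j,c_j},\qquad H_{j,M}\ll Z_3\ \ (j<i),\qquad Z_4\ll H_{j,c_j}\ \ (j>i),\label{eq:blocks}\\
H_{j,r}\ll X_{j-1}\ \ (r<c_j),\qquad H_{j,r-1}-[g_{j,r}]\ll X_j\le X_{j-1}\le X\ \ (r\ge1).\label{eq:low}
\end{gather}

\begin{lemma}\label{lem:values}
Under a $c$-phase $p$ strategy, $\val(k_j)=X_j$. A riding node $d_{j,a}$ has value $Z_p+[o_{\theta_p,a}]$, and a node $d_{j,a}$ moving to $e_{j,a,c_j}$ has value $H_{j,c_j}$. The remaining storage nodes have these values:
\[
\begin{array}{lll}
p=0: & d_{j,0},\ j<j_0 & X+\min_{a\in U_M}([o_{\theta_0,a}]+[l_{j,a}])\\
p=1: & d_{i,a}\text{ moving to }q_{i,s} & X+[\lambda]\\
p=1: & d_{i,a}\text{ moving to }e_{i,a,s+1} & X+[\lambda]+\min_{a'\in R\setminus\{a\}}[l_{i,a'}]\\
p=2: & d_{i,a},\ a\in R & H_{i,s}+\min_{a'\in Q}[l_{i,a'}]\\
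p=3: & d_{i,a},\ a\in\hat U_{s+1} & H_{i,s+1}.
\end{array}
\]
Moreover, the following holds.
\begin{enumerate}
\item If $c_j>0$, then $\val(f_{j,c_j})=X_{j-1}$. Every other $f_{j,r}$ has value $\ll X_{j-1}$, except for $f_{i,s+1}$ in phase~3.
\item $\val(q_{i,s})=X+[\lambda]$, and every other $q_{j,r}$ has value $\ll Z_p$.
\item $\val(\theta_p)=Z_p$ and $\val(\theta_{p+1})=Z_{p+1}$, and every other signal has value $\ll Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assign the stated values to the nodes of player~0, and extend them to player~1 by the equations of Lemma~\ref{lem:eval}. We derive (1)--(3) and then check the equations of player~0. Note that $\val(h_{j,r})=H_{j,r}$.

\emph{The nodes $f$ and $g$.} If $c_j>0$, the anchor of digit $j$ has value at least $H_{j,c_j}$. Hence $\val(f_{j,c_j})=X_{j-1}$, and $\val(g_{j,c_j})=T_j$ for all $j$. For $r<c_j$, the nodes $f_{j,r}$ and $g_{j,r}$ have value at most $H_{j,r}$. For $r>c_j$, the anchor has value at most $H_{j,r-1}$, unless $p=3$ and $(j,r)=(i,s+1)$. In both cases \eqref{eq:low} shows that $f_{j,r}$ and $g_{j,r}$ have value $\ll X_{j-1}$. In the excepted case, $\val(f_{i,s+1})=Z_4$. This proves (1), and (3) for signals of type~0.

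\emph{The nodes $q$.} They all have value at most $\val(\lambda)=X+[\lambda]$, with equality for $q_{i,s}$ by \eqref{eq:blocks}. For $p=3$, this gives (2). For $p\le2$, every other $q_{j,r}$ has a successor of value $\ll X$. This is $g_{j,r}$ if $r\ne c_j$. Otherwise $j>i$, and it is $g_{i,M}$.

\emph{Types 1 and 2.} We always have $\val(\alpha)=Z_1$. By (2), every $\beta_{j,r}\neq\beta_{i,s}$ has value $\ll Z_p$. In phase~0 the node $d_{i,w_s}$ rides, so $\val(\beta_{i,s})\ll X$. Later it has value at least $X+[\lambda]$, so $\val(\beta_{i,s})=Z_2$.

\emph{Type 3.} In phases 0 and 1, $\val(\gamma_{i,s})\ll X$, because $\gamma_{i,s}$ has higher priority than $\lambda$. In phases 2 and 3 we have $\val(d_{i,w_s})\ge T_i$, so $\val(\gamma_{i,s})=Z_3$. Now consider another $\gamma_{j,r}$. If $\val(g_{j,r})\ll X$, we are done. Otherwise, either $j>i$ and $r=c_j$, or $p=3$ and $(j,r)=(i,s+1)$. In both cases $d_{j,w_r}$ rides, by the choice of $w_r$. Hence $\val(\gamma_{j,r})\ll Z_p$. Together with \eqref{eq:chain}, this proves (3).

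\emph{The equations of player 0.} For selectors, riding nodes and nodes moving to $q_{i,s}$, they follow from (1)--(3). If $d_{j,a}$ moves to $e_{j,a,c_j}$, then all $d_{j,a'}$ with $a'\in\hat U_{c_j}$ have value at least $H_{j,c_j}$. For $j<i$ and $p=3$, this uses \eqref{eq:blocks}. So the minimum at $e_{j,a,c_j}$ is attained by $h_{j,c_j}$. The same argument applies to $e_{i,a,s+1}$ in phase~3. In the three remaining cases, \eqref{eq:chain} and \eqref{eq:blocks} show that the minimum is attained at one of the nodes $l$ in the stated formula.
\end{proof}

\subsection{Lower Bound Proof}

\begin{lemma}\label{lem:step}
Let $\sigma$ be a $c$-phase $p$ strategy. If $p<3$, then $\loc(\sigma)$ and $\glo(\sigma)$ are $c$-phase $(p+1)$ strategies. If $p=3$ and $c^+\ne(M,\dots,M)$, then both are the $c^+$-phase 0 strategy.
\end{lemma}

\begin{proof}
Let $\sigma'$ be the claimed strategy, with values $\val'$. For $p=0$, its choices on $R$ are fixed in Case~8. For each node $v$ of player~0, we check two properties.
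\begin{enumerate}
\item[(L)] $\sigma'(v)$ is the unique successor of greatest value under $\val$.
\item[(G)] Among the successors of $v$ in the arena of $\sigma$, the node $\sigma'(v)$ is the unique one of greatest value under $\val'$.
\end{enumerate}
These give the claim for $\loc$ and, by Lemma~\ref{lem:glo}(2), for $\glo$. A successor $u$ lies in the arena only if $\val(u)\ge\val(v)$. Call such a successor \emph{admissible}.

We first survey the successors of a storage node $d_{j,a}$.
\begin{itemize}
\item For $a\ge1$, the \emph{fresh} successor $o_{\theta_{p+1},a}$ has value $\approx Z_{p+1}$, and $o_{\theta_p,a}$ has value $\approx Z_p$.
\item All other $o_{\theta,a}$, all $q_{j,r}\ne q_{i,s}$ and all $e_{j,a,r}$ with $r<c_j$ have value $\ll Z_p$, by Lemma~\ref{lem:values} and \eqref{eq:low}.
\item Call $e_{j,a,r}$ \emph{blocked} if $r>c_j$ and $(j,r)\ne(i,s+1)$. By \eqref{eq:code}, there is then an $a'\in U_r\setminus\{a\}$ outside $U_{c_j}$, and also outside $U_{s+1}$ if $j=i$. The node $d_{j,a'}$ rides under both $\sigma$ and $\sigma'$. Under either strategy, the value of $e_{j,a,r}$ is at most that of $d_{j,a'}$ plus $[l_{j,a'}]$. Under $\sigma$, this bound is $\approx Z_p$.
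\item The only other possible successors are $e_{j,a,c_j}$, of value at most $H_{j,c_j}$, and, if $j=i$ and $a\in\hat U_{s+1}$, the nodes $e_{i,a,s+1}$ and $q_{i,s}$.
\end{itemize}

\emph{Case 1: selectors.} By Lemma~\ref{lem:values}(1), the current successor of $k_j$ is the only admissible one, unless $p=3$ and $j<i$. In that case $f_{i,s+1}$ is the unique best successor, both before and after the step.

\emph{Case 2: $d_{j,a}$ rides under $\sigma$ and $\sigma'$.} If $j=i$, then $a\notin\hat U_{s+1}$. The successor $e_{j,a,c_j}$ exists only if $j<i$ and $p=3$, and then it is not admissible by \eqref{eq:blocks}. So only the current successor, the fresh one and blocked ones can be admissible, and (L) follows. After the step, the old successor has value $\ll Z_{p+1}$ by Lemma~\ref{lem:values}(3). If a blocked successor is admissible, its node $a'$ satisfies $[o_{\theta_p,a'}]>[o_{\theta_p,a}]$. The next signal reverses this order. So the new value of the blocked successor is at most
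\[
Z_{p+1}+[o_{\theta_{p+1},a'}]+[l_{j,a'}]<Z_{p+1}+[o_{\theta_{p+1},a}].
\]
This proves (G).

\emph{Case 3: $d_{j,a}$ starts to ride.} Either $p=2$, $j<i$ and $a\in U_M$, or $p=3$, $j=i$ and $a\in U_s\setminus U_{s+1}$. In both cases $Z_p\ll H_{j,c_j}\ll Z_{p+1}$, so only the current and the fresh successor are admissible. The current one still has value at most $H_{j,c_j}$ after the step. Both (L) and (G) follow.

\emph{Case 4: $d_{j,a}$ keeps a successor $e_{j,a,r}$, and is not a node of $R$ in phase 1.} We claim that no other successor is admissible. For an anchor with $j<i$, all other successors have value $\ll X$ by \eqref{eq:low}. Every other node in this case has value $\gg Z_{p+1}$ and $\gg X+[\lambda]$, by \eqref{eq:chain} and \eqref{eq:blocks}. This leaves two successors to exclude, both for $j=i$ and $a\in Q$. For $p\le1$, the node $e_{i,a,s+1}$ has value $\ll H_{i,s}$, because of its edges towards $R$. For $p=3$, the node $e_{i,a,s}$ has value at most $H_{i,s}\ll H_{i,s+1}$.

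\emph{Case 5: $p=0$, the anchors with $j<j_0$.} The successor $e_{j,0,0}$ has value $H_{j,0}$ before and after the step. Every other successor has an edge towards a node that rides or belongs to $R$ in digit $i$. Its value is therefore $\ll H_{j,0}$ at both times.

\emph{Case 6: $p=2$, the nodes $d_{i,a}$ with $a\in Q$.} All $d_{i,a'}$ with $a'\in\hat U_{s+1}$ have value at least $H_{i,s}$. Hence $\val(e_{i,a,s+1})>H_{i,s}$, while all other successors have value at most $H_{i,s}$. This is (L). Case~4 for phase~3 gives (G).

\emph{Case 7: $p=1$, the nodes $d_{i,a}$ with $a\in R$.} All $d_{i,a'}$ with $a'\in\hat U_{s+1}$ have value at least $X+[\lambda]$. Hence $\val(e_{i,a,s+1})>X+[\lambda]=\val(q_{i,s})$, and all other successors have value $\ll X+[\lambda]$. This is (L). Case~4 for phase~2 gives (G).

\emph{Case 8: $p=0$, the nodes $d_{i,a}$ with $a\in R$.} Since $|R|\ge2$, the node $e_{i,a,s+1}$ has an edge towards another riding node. So $q_{i,s}$ is the unique best successor, and $\loc$ selects it. The node $e_{i,a,s+1}$ is admissible only if $a$ minimizes $[o_{\theta_0,a}]$ over $R$. For $\glo$, let $\sigma'$ move $d_{i,a}$ to $e_{i,a,s+1}$ if that edge lies in the arena, and to $q_{i,s}$ otherwise. This is a phase~1 strategy, and (G) follows from the ranking of successors in Case~7.
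\end{proof}

\begin{theorem}\label{thm:lower}
For every sufficiently large $b$ and every $n\ge b+3$, there is a parity game with $n$ nodes of player~0, $O(n2^b)$ nodes and $O(n^22^b)$ edges, together with an initial strategy, on which both $\loc$ and $\glo$ take at least
\[
2^{\,n-O(b+n\log b/b)}
\]
iterations. In particular, $O(n^2)$ nodes suffice for $2^{n-O(n\log\log n/\log n)}$ iterations. For each fixed $\varepsilon>0$, $O(n)$ nodes and $O(n^2)$ edges suffice for $\Omega((2-\varepsilon)^n)$ iterations.
\end{theorem}

\begin{proof}
Take $G_{L,b}$ with $L=\lfloor(n-1)/(b+2)\rfloor$. Pad it to $n$ nodes of player~0 by negligible nodes whose only successor is $x$. Start with a phase~1 strategy for $c=0$. By Lemma~\ref{lem:step}, both policies pass through all counter states other than the last. This takes at least $4(M+1)^L-6\ge M^L$ iterations. Now apply Lemma~\ref{lem:code} and Fact~\ref{fact:size}. For the last two claims, take $b=\lfloor\log_2n\rfloor$ and a large constant $b$, respectively.
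\end{proof}

\begin{corollary}\label{cor:tight}
Let $N(n)\ge n^3$ satisfy $\log N(n)=o(n/\log n)$. On parity games with $n$ nodes of player~0 and at most $N(n)$ nodes, the worst-case number of iterations is $2^{n\pm o(n)}$, both for $\loc$ and for $\glo$.
\end{corollary}

\section{Mean Payoff, Discounted Payoff and Simple Stochastic Games}\label{sec:other}

\subsection{Transfer of the Lower Bound}

Suppose that player~1 always takes the first successor listed in Table~\ref{tab:game}. Then every play reaches $x$ or a selector, and from a selector it visits selectors of increasing index until it reaches $x$. So player~1 wins everywhere. By Lemmas~\ref{lem:eval} and~\ref{lem:values}, all cycle components of the initial strategy equal $x$. Hence our games are \emph{1-sink games} by \cite[Section~5]{Fri11}.

For such games, the following is shown in \cite[Section~9]{Fri11}. Under any strategy that is at least as good as the initial one, $\prec_\sigma$ coincides with the order of the values in the discounted payoff game given by the standard reductions \cite{Pur95,ZP96}. The further reduction to simple stochastic games preserves the order of values. None of these reductions adds nodes of player~0.

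\begin{corollary}
On mean payoff and discounted payoff games of polynomial size, Puri's algorithm may need $2^{n-o(n)}$ iterations with either policy. The same holds for $\loc$ on simple stochastic games.
\end{corollary}

\subsection{Affine Systems}

For stochastic games we can prove much more. A \emph{simple stochastic game} has nodes of the players Max and Min, average nodes with given transition probabilities, and two sinks $0$ and $1$. Max maximizes the probability of reaching sink~$1$. Our games will have no Min nodes. They are thus MDPs, with the Max nodes as states and their edges as actions, and $\loc$ is Howard's policy iteration. As usual, a node without a strictly better successor keeps its choice.

An \emph{affine system} has $n$ real variables $\xi_1,\dots,\xi_n$. Each variable has an ordered list of rational \emph{forms}
\[
\varphi(\xi)=r+\sum_wA_w\xi_w\qquad\text{with }|A_w|\le\frac1{2n+2}.
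\]
The coefficients may have either sign. A \emph{selection} equates each variable with one of its forms, and the resulting equations have a unique solution $\xi$. A form $\varphi$ of variable $v$ is \emph{improving} if $\varphi(\xi)>\xi_v$. One \emph{step} moves every variable that has an improving form to the first such form in its list.

\begin{lemma}\label{lem:affine}
Every affine system is simulated step by step by $\loc$ on a simple stochastic game that halts almost surely. The game has one Max node per variable, one edge out of it per form, no Min nodes, and an encoding length polynomial in that of the system.
\end{lemma}

\begin{proof}
Let $\varphi=r+\sum_wA_w\xi_w$ be the $a$-th form of $v$. Put $\zeta=(1-\sum_wA_w)/(n+1)$, so that $\zeta\ge1/(2n+2)\ge|A_w|$. The $a$-th edge of $v$ leads to a new average node, which returns to $v$ with probability $1-\delta^a$. Conditional on the other outcome, it moves to each Max node $w$ with probability $A_w+\zeta$, to sink~$1$ with probability $\zeta/2+\kappa r$, and to sink~$0$ with probability $\zeta/2-\kappa r$. For small $\kappa>0$, this is a probability distribution, and the game halts almost surely.

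Fix a selection with solution $\xi$. Put $\Sigma=\sum_w\xi_w$ and $P_w=\frac12+\kappa(\xi_w+\Sigma)$. Since $\sum_w(A_w+\zeta)=1-\zeta$, we have
\[
\sum_w(A_w+\zeta)P_w+\frac\zeta2+\kappa r=\frac12+\kappa\bigl(\varphi(\xi)+\Sigma\bigr).
\]
So the $P_w$ are the values of the Max nodes, and the average node of $\varphi$ has value $P_v+\delta^a\kappa(\varphi(\xi)-\xi_v)$. By Cramer's rule there is a polynomially bounded $D$ such that, for all selections, every nonzero $|\varphi(\xi)-\xi_v|$ lies between $2^{-D}$ and $2^D$. With $\delta=2^{-2D-1}$, the best successor of $v$ belongs to its first improving form, if there is one.
\end{proof}

\subsection{Lower Bound Construction}

Fix $L,\Gamma\ge1$ and $M\ge2$. We build a counter with digit variables $d_1,\dots,d_L$, in which $d_j=r\Delta_j$ represents the value $r\in\{0,\dots,M\}$. Digit $j$ belongs to \emph{group} $g(j)=\lceil j/\Gamma\rceil$. Each group $g$ has two \emph{scanner} variables $u_g$ and $v_g$, which find the digit to be incremented. So $n=L+2\lceil L/\Gamma\rceil$. Put
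\begin{gather*}
B=2(n+M+1),\qquad\Delta_j=B^{3j},\qquad u=\sum_gu_g,\qquad v=\sum_gv_g,\\
\phi_j=u-4^jB^{1-3j}v,\qquad
\psi_g=\sum_{j:\,g(j)<g}\Bigl(M-\frac{d_j}{\Delta_j}\Bigr)-\frac12-LM(u+2.6).
\end{gather*}
Let $\eta>0$ be a small parameter.

The list of $d_j$ begins with the \emph{reset form} $v/B-\Delta_j$ and continues with
\[
C_0,\ C_0',\quad C_1',\ C_1,\quad C_2',\ C_2,\quad\dots,\quad C_M',\ C_M,
\]
where $C_r=r\Delta_j$ and $C_r'=r\Delta_j+\eta\phi_j$.

Both scanners of group $g$ have a \emph{scan form} $(j,r,e)$ for each $j$ with $g(j)=g$, each $0\le r<M$ and each $e\in\{0,1\}$, in lexicographic order. For $u_g$ and $v_g$, respectively, this form is
\[
4^j\Bigl(r+\frac14+\frac e{10}-\frac{d_j}{\Delta_j}\Bigr)\qquad\text{and}\qquad
B^{3j-1}\Bigl(r+\frac34+\frac e{10}-\frac{d_j}{\Delta_j}\Bigr).
\]
If digit $j$ represents a value above $r$, the form is negative, and we call it \emph{spent}. For $g=1$, the scan forms are followed by the form $O=0$. For $g>1$, they are preceded by $O'=\eta\psi_g$ and $O=0$, in this order. All coefficients are at most $1/B$ in absolute value if $\eta$ is small.

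For a counter state $c\ne(M,\dots,M)$, define $i$, $s$ and $c^+$ as in Section~\ref{sec:lower}. We use two selections.
\begin{itemize}
\item In $\pi_c$, each $d_j$ is on $C_{c_j}$. The scanners of group $g(i)$ are on $(i,s,0)$, those of later groups on $O'$, and those of earlier groups on $O$.
\item In $\pi'_c$, each $d_j$ with $j<i$ is on its reset form, and each $d_j$ with $j\ge i$ is on $C'_{c^+_j}$. The scanners of group $g(i)$ are on $(i,s,1)$, and all others on $O$.
\end{itemize}

\begin{lemma}\label{lem:counter}
For a suitable $\eta$ of polynomial encoding length, one step leads from $\pi_c$ to $\pi'_c$. If $c^+\ne(M,\dots,M)$, the next step leads to $\pi_{c^+}$.
\end{lemma}

\begin{proof}
We compute all values at $\eta=0$. Each comparison below is either strict there, or concerns two forms that differ by $\eta\phi_j$ or $\eta\psi_g$, with $\phi_j$ or $\psi_g$ nonzero there. All these quantities are rationals of polynomial length, and the solution moves by at most $\eta2^{D}$ for a polynomially bounded $D$. So the comparisons remain valid for some $\eta$ of polynomial length. Put $\rho=4/B^3<1/3$.

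\emph{From $\pi_c$.} Here $d_j=c_j\Delta_j$, $u=\frac14\cdot4^i$ and $v=\frac34B^{3i-1}$. Hence $\psi_g<0$ for all $g$. Also $\phi_j=4^i(\frac14-\frac34\rho^{j-i})$, which is negative for $j=i$ and positive for $j>i$.

For $j<i$, the reset form has value at least $(\frac34B-1)\Delta_j>M\Delta_j$, so $d_j$ moves to it. For $j\ge i$, the reset form is negative, and the forms $C_r,C'_r$ with $r<c_j$ are smaller than $d_j$. Hence the first improving form is $C'_{c_j}$ for $j>i$, and $C'_{s+1}$ for $j=i$.

The scanners of group $g(i)$ are positive, and all their earlier forms are zero or spent. They move to $(i,s,1)$. The scanners of later groups move from $O'$ to $O$. Those of earlier groups have only spent scan forms and stay on $O$. The result is $\pi'_c$.

\emph{From $\pi'_c$.} Here $u=-0.65\cdot4^i$ and $v=-0.15B^{3i-1}$. We have $d_j=c_j^+\Delta_j$ for $j\ge i$, and $d_j<0$ for $j<i$. For $j\ge i$, the reset form is negative and $\phi_j=4^i(-0.65+0.15\rho^{j-i})<0$, so $d_j$ moves to $C_{c_j^+}$. For $j<i$, the variable $d_j$ moves to $C_0$.

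Let $i'$ be the least index with $c^+_{i'}<M$, and let $s'=c^+_{i'}$. Suppose first that $i>1$. Then $(i',s')=(1,0)$, $u<-2.6$ and $d_1<0$. So $\psi_g>0$ for all $g>1$, and the form $(1,0,0)$ is positive. No scanner is positive, so every scanner moves to the first form in its list, as required.

Now suppose that $i=1$. Then $u=-2.6$, and for $g>1$ we have $\psi_g>0$ if $g>g(i')$ and $\psi_g<0$ otherwise. A scanner of a group $g>1$ is on $O$. It moves to $O'$ if $g>g(i')$, moves to $(i',s',0)$ if $g=g(i')$, and stays if $g<g(i')$.

The scanners of group~1 are on $(1,s,1)$, with values $-2.6$ and $-0.15B^2$. Their other spent forms of digit~1 are smaller. So are their spent forms of digits $j\ge2$, whose values are at most $-0.65\cdot4^j$ and $-0.15B^{3j-1}$. Hence they move to $(i',s',0)$ if $g(i')=1$, and to $O$ otherwise. The result is $\pi_{c^+}$.
\end{proof}

\begin{theorem}\label{thm:ssg}
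Let $n\ge4$. There are simple stochastic games with $n$ Max nodes and no Min nodes, together with initial strategies, as follows.
\begin{enumerate}
\item For every $m\ge21n$, at most $m$ edges leave Max nodes, and $\loc$ takes at least $\lfloor m/7n\rfloor^{n-2}$ iterations.
\item For every sufficiently large $k$, all Max nodes have outdegree at most $k$, and $\loc$ takes at least $(c_0k/\log k)^{n-3}$ iterations, where $c_0>0$ is an absolute constant.
\end{enumerate}
The encoding lengths are polynomial in $m$, and in $n$ and $k$, respectively.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:affine} and~\ref{lem:counter}, $\loc$ takes at least $2(M+1)^L-3\ge(M+1)^L$ iterations from $\pi_0$. Each list has at most $2\Gamma M+3$ forms, and there are at most $L(6M+7)\le7L(M+1)$ forms in total.

For (1), take $L=\Gamma=n-2$ and $M+1=\lfloor m/7n\rfloor$.

For (2), take $\Gamma=\lceil\log_2k\rceil$, $M=\lfloor(k-3)/(2\Gamma)\rfloor$ and $L=\lfloor(n-2)/(1+2/\Gamma)\rfloor$. The system has at most $n$ variables, and we pad the game with Max nodes leading to a sink. Since $L\ge n-3-2n/\Gamma$ and $M+1\le2^\Gamma$, we get $(M+1)^L\ge(M+1)^{n-3}4^{-n}$. Finally, $M+1=\Omega(k/\log k)$.
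\end{proof}

There are at most $(m/n)^n$ strategies, and none is visited twice. So part~(1) is optimal up to a factor of $2^{O(n)}(m/n)^2$. For $m=n^2$ it gives $n^{n-o(n)}$ iterations. Every action in these MDPs halts with positive probability, so they can also be written as discounted MDPs with an additional absorbing state.

\section{Conclusion}

We have shown that the locally and the globally optimizing policy have the same worst-case growth rate on parity games of polynomial size, namely a factor of two for each node of player~0. Large outdegrees cannot raise this rate. On stochastic games they can: there, the locally optimizing policy may visit nearly as many strategies as exist, on a logarithmic scale.

Three questions are not settled here. Our parity games have unbounded outdegree, and the exact base for outdegree two remains open. They also use many nodes of player~1, so we do not improve the constant of \cite{Fri11} in terms of the total number of nodes. Finally, for mean payoff and discounted payoff games of polynomial size, our results leave the worst case between $2^{n-o(n)}$ and $2^{O(n\log n)}$.

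\end{document}
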